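\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}_s}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\tL}{\widetilde L}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\PV}{P.V.}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Singular solutions of the fractional Monge--Amp\`ere equation]{Singular solutions of the fractional Monge--Amp\`ere equation and of its obstacle problem}
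\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s\in(1/2,1)$ and $\vep>0$ we construct, in high dimension, a uniformly elliptic classical solution of the fractional Monge--Amp\`ere equation $\D u=1$ that is not of class $C^{2s+\vep}$. The construction also shows that $C^{1+s}$ regularity fails in the obstacle problem for $\D$ in a ball, and that solutions of nonlocal Bellman equations with smooth homogeneous kernels need not be $C^{1,1}$.
\end{abstract}

\maketitle

\section{Introduction}

A convex solution of $\det D^2u=1$ can be singular only if the equation degenerates, as it does in Pogorelov's example. Once the solution is semiconcave, the equation is uniformly elliptic, the Evans--Krylov theorem applies, and Schauder theory gives $u\in C^\infty$. Caffarelli and Charro \cite{CC} began the corresponding program for the fractional Monge--Amp\`ere operator
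\begin{equation}\label{eq:MA}
\D u(x)=\inf_{A\in\M}\frac{c_{N,s}}2\int_{\R^N}\frac{u(x+y)+u(x-y)-2u(x)}{|A^{-1}y|^{N+2s}}\,dy,\qquad \frac12<s<1.
\end{equation}
The infimum runs over the set $\M$ of positive definite symmetric matrices with determinant one. They proved that very eccentric matrices can be discarded when $u$ is Lipschitz and semiconcave and $\D u$ has a positive lower bound. The nonlocal Evans--Krylov theorem of Caffarelli--Silvestre \cite{CS} and Serra \cite{Serra} then gives $C^{2s+\alpha}$ regularity for some small $\alpha>0$.

In this paper, we show that the last step of the program, from classical solutions to smooth ones, is false. Throughout, $s\in(1/2,1)$ and $0<\vep<1-s$ are arbitrary.

\begin{thm}\label{thm:MA}
There exist a dimension $N$, an exponent $\beta\in(2s,2s+\vep)$, and a bounded, Lipschitz, semiconcave function $u\in C^\beta(\R^N)$ such that
\[
\D u=1\quad\hbox{in the unit ball}~\Ball_1
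\]
in the classical sense. At all points of $\Ball_1$, the infimum in \eqref{eq:MA} is attained in one compact subset of $\M$. Moreover, for some $u_0\in C^\infty(\R^N)$ and some proper linear subspace $\Sigma$,
\[
C^{-1}\dist(x,\Sigma)^\beta\leq u_0(x)-u(x)\leq C\dist(x,\Sigma)^\beta\quad\hbox{in}~\Ball_1.
\]
In particular, $u$ is not $C^{2s+\vep}$ in any neighborhood of the origin.
\end{thm}

The exponent in the Evans--Krylov theorem also matters for free boundaries. Solutions of the obstacle problem are $C^{1+s}$ for the fractional Laplacian, by Caffarelli--Salsa--Silvestre \cite{CSS}, and for other linear operators with homogeneous kernels, see \cite{FRS} for the problem in the whole space and \cite{RTW} for the problem in a ball. Convex fully nonlinear operators were treated by Caffarelli--Ros-Oton--Serra \cite{CRS}, and the operator $\D$ by Jhaveri--Stinga \cite{JS}. Both \cite[Theorem 1.3]{CRS} and \cite[Theorem 1.4]{JS} contain an exceptional alternative. At points where the contact set has zero density, the distance from the solution to the obstacle is only shown to decay with an exponent slightly larger than $2s$. Our second result shows that such slow decay does occur.

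\begin{thm}\label{thm:obstacle}
Let $N$, $\beta$ and $\Sigma$ be as in Theorem \ref{thm:MA}. There exist a ball $\Ball$ centered at the origin, smooth functions $\psi>\phi$ on $\R^N$ with $D^2\phi>0$ in $\Ball$, and a bounded, Lipschitz, semiconcave classical solution of
\[
\begin{cases}
\D u\geq u-\phi>0&\hbox{in}~\Ball\\
u\leq\psi&\hbox{in}~\R^N\\
\D u=u-\phi&\hbox{in}~\Ball\cap\{u<\psi\}
\end{cases}
\]
such that $\psi-u$ is comparable to $\dist(\cdot,\Sigma)^\beta$ in $\Ball$. In particular, $u\notin C^{1+s}_{\rm loc}(\Ball)$.
\end{thm}

These examples are local. We do not impose the conditions at infinity of \cite{CC,JS}, and we do not estimate $N$.

Next we consider uniformly elliptic Bellman equations. For a positive semidefinite matrix $B$, let $L_B$ be the operator with symbol $-\langle B\xi,\xi\rangle^s$, so that $\D=\inf_{A\in\M}L_{A^2}$. Semiconvexity estimates for equations built from these operators are due to Cabr\'e--Dipierro--Valdinoci \cite{CDV}. Ros-Oton, Torres-Latorre and Weidner \cite{RTW} extended them to general smooth kernels. They asked whether solutions are more regular than the Evans--Krylov theorem predicts and, specifically, whether they are $C^{1,1}$ when $s\geq1/2$. Smoothness is known for a special class of equations, see Yu \cite{Yu}. In general the answer is negative.

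\begin{thm}\label{thm:Bellman}
There exist $n\leq C(\vep^{-2}+(2s-1)^{-2})$, with $C$ absolute, an exponent $\beta\in(2s,2s+\vep)$, a compact set $\mathcal A$ of positive definite $n\times n$ matrices, and $U\in C^\beta_c(\R^n)$ such that
\[
\sup_{B\in\mathcal A}L_BU=0\quad\hbox{and}\quad C^{-1}|x|^\beta\leq U\leq C|x|^\beta\quad\hbox{in}~\Ball_1,
\]
for some other constant $C$.
\end{thm}

This function also solves, in $\Ball_1$, the obstacle problem with zero obstacle for an operator in the class of \cite{CRS}. For second order Bellman equations, solutions that are not $C^{2,1}$ were recently found by Fern\'andez-Real \cite{FR}.

The proofs rest on two results of independent interest. The first provides the blow up. It grows faster than $|x|^{2s}$, so we use the renormalized operator $\tL_Bv=L_Bv-L_Bv(0)$ defined in section \ref{sec:prelim}.

\begin{thm}\label{thm:profile}
There exist $n$ and $\beta$ as in Theorem \ref{thm:Bellman}, a number $\lambda\in(0,1)$, a function $v$, and a field $\bB$ of positive definite matrices, both analytic in $\R^n\setminus\{0\}$, such that
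\[
v(\lambda x)=\lambda^\beta v(x),\qquad D^2v(x)>0,\qquad \bB(\lambda x)=\bB(x).
\]
For every $x\neq0$, the function $\tL_{\bB(x)}v$ is nonpositive, its zeros in $\R^n\setminus\{0\}$ are exactly the points $\lambda^jx$, $j\in\Z$, and its Hessian at $x$ is negative definite.
\end{thm}

As in the work of Nadirashvili--Vl\u{a}du\c{t} \cite{NV} on nonconvex equations, we choose the function first and the equation afterwards. Here the equation has to be convex, so each point must be a global maximum of $\tL_Bv$ for some $B$. Our function is an explicit sum of ridges whose directions change cyclically from one scale to the next. An operator acting along a ridge turns it into a concave function. A small change of $B$, acting on the preceding ridge, then adds any small linear function and moves the maximum to the required point.

The second result says that any such family of operators is hidden inside $\D$ in a higher dimension. Let $X$ denote a standard Gaussian vector, and set $M=\S^{n-1}\times\S^1$. We identify $M$ with the quotient of $\R^n\setminus\{0\}$ by $x\sim\lambda x$.

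\begin{thm}\label{thm:universal}
Let $\bB$ be any analytic map from $M$ to the positive definite $n\times n$ matrices. There exist $N$, a linear surjection $P:\R^N\to\R^n$, an embedding $x\mapsto A_x$ of $M$ into $\M$ with
\[
PA_x^2P^t=\bB(x),
\]
and an even $2s$-homogeneous function $\Theta_0$, smooth and positive in $\R^N\setminus\{0\}$, with the following property. The minimum of $F(A)=\E\,\Theta_0(AX)$ over $\M$ equals $1$, it is attained exactly on $Z=\{A_x:x\in M\}$, and the Hessian of $F$ is positive definite in the directions normal to $Z$.
\end{thm}

We will see that $F(A)=L_{A^2}u_0$ in $\Ball_1$ for a smooth $u_0$. Thus the optimal matrices in \eqref{eq:MA} can fill a whole manifold, whereas in the second order case there is only one. This is the reason for the failure of Schauder theory. The function $u_0-v\circ P$ solves $\D u=1$ to leading order near $\ker P$. We remove the error by a fixed point argument in weighted spaces, following the method of Caffarelli--Hardt--Simon \cite{CHS} and the treatment of periodic ends by Taubes \cite{Taubes}.

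Section \ref{sec:prelim} contains notation and the construction of $u_0$. We prove Theorem \ref{thm:profile} in section \ref{sec:profile} and Theorem \ref{thm:universal} in section \ref{sec:universal}. The first three theorems are deduced from them in section \ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\sigma=2s\in(1,2)$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\delta(w,x,y)=w(x+y)+w(x-y)-2w(x)$. In any dimension, let
\[
\Theta w(x;e)=c_s\int_0^\infty\delta(w,x,te)\,\frac{dt}{t^{1+\sigma}}.
\]
This is even and $\sigma$-homogeneous in $e$. The constant $c_s>0$ is chosen so that
\begin{equation}\label{eq:gauss}
L_Bw(x)=\E\,\Theta w(x;B^{1/2}X).\qquad\hbox{Hence}\qquad L_B(w\circ P)=(L_{PBP^t}w)\circ P
\end{equation}
for every linear map $P$. If $B>0$, then $L_Bw(x)=\frac12\int\delta(w,x,y)K_B(y)\,dy$, where the kernel in $\R^n$ is $K_B(y)=c_{n,s}(\det B)^{-1/2}\langle B^{-1}y,y\rangle^{-(n+\sigma)/2}$.

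Fix $\vartheta\in(0,2-\sigma)$. For $z\in\R$, let $\mathcal X^z$ and $\mathcal Y^z$ be the spaces of functions on $\R^n\setminus\{0\}$ for which $\sup_{\rho>0}\rho^{-z}\|w(\rho\,\cdot)\|$ is finite, with the norm taken in $C^{2+\vartheta+\sigma}(\Ball_2\setminus\Ball_1)$ and $C^{2+\vartheta}(\Ball_2\setminus\Ball_1)$, respectively. If $\sigma<z<2$, a function $w\in\mathcal X^z$, extended by $w(0)=0$, has a $(z-1)$-H\"older gradient. Therefore
\begin{equation}\label{eq:deltas}
|\delta(w,x,y)-\delta(w,0,y)|\leq C\min\{|y|^z,|x||y|^{z-1}\},
\end{equation}
and we may define
\[
\tL_Bw(x)=\frac12\int_{\R^n}\big(\delta(w,x,y)-\delta(w,0,y)\big)K_B(y)\,dy.
\]
By scaling and the smoothness of $K_B$, the operator $\tL_B$ and its derivatives in $B$ are bounded from $\mathcal X^z$ to $\mathcal Y^{z-\sigma}$, locally uniformly in $B>0$.

\subsection{A substitute for quadratic polynomials}

\begin{lem}\label{lem:background}
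Let $\Theta_0$ be even, $\sigma$-homogeneous and smooth in $\R^N\setminus\{0\}$. There is a smooth function $u_0$, bounded with all its derivatives, such that $D^2u_0(0)>0$ and $\Theta u_0(x;\cdot)=\Theta_0$ for all $x\in\Ball_1$.
\end{lem}

\begin{proof}
The transform $f\mapsto\int_{\S^{N-1}}|\xi\cdot e|^\sigma f(\xi)\,d\xi$ multiplies spherical harmonics of even degree $j$ by $c(-1)^{j/2}\Gamma(\frac{j-\sigma}2)/\Gamma(\frac{j+N+\sigma}2)$, with $c\ne0$, see \cite{Rubin}. It is thus a bijection on smooth even functions, and $\Theta_0$ is the transform of a smooth $f$.

Given $g\in C_c^\infty(\R)$ with $\int g=0$, a suitable multiple $\tau_g$ of $|t|^{\sigma-1}*g$ is bounded with all its derivatives and satisfies $\Theta\tau_g(\cdot\,;1)=g$. Take $g=1$ on $[-1,1]$. Take also $g_1=0$ near $[-1,1]$ with $\tau_{g_1}''(0)=c\int g_1|t|^{\sigma-3}\,dt>0$. For large $C$, the function
\[
u_0(x)=\int_{\S^{N-1}}\tau_g(\xi\cdot x)f(\xi)\,d\xi+C\sum_{i}\tau_{g_1}(x_i)
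\]
has the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:profile}}\label{sec:profile}

\subsection{The function $v$}

Let $\ell=20/(\sigma-1)$. Let $p$ be a large absolute integer, and let $m$ be an even integer larger than a large absolute multiple of $\ell p+p/\vep$. Set
\[
\nu=10m,\quad d=\nu+6,\quad n=md,\quad \omega=\frac{\ell p}m\leq1,\quad \gamma=\sigma-\frac{10-2\sigma+\omega}{\ell}\in(1,\sigma).
\]
We then fix a small $\varkappa>0$ and, last of all, a large $R$. The constants $c$, $C$ and those implicit in $\lesssim$ and $\approx$ are independent of $R$. The symbols $R^{O(\ell)}$ and $R^{-O(\ell)}$ stand for $R^{C\ell}$ and $R^{-C\ell}$ with $C$ absolute, in particular independent of $p$ and $m$.

Split $x\in\R^n$ into blocks $x_j\in\R^d$, $j\in\Z/m\Z$. Block $j$ is \emph{wide in generation} $k\in\Z$ if $k-j\in\{0,\dots,p\}$ modulo $m$, and \emph{narrow} otherwise. Let $T$ be the linear map that sends block $j$ to block $j+1$, multiplied by $R^{-2}$ if $j$ is wide in generation $0$ and by $R^{-2-\ell}$ if not. Then
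\[
|x|_k:=|T^{-k}x|=\Big(\sum_j|x_j/w_j^k|^2\Big)^{1/2},
\]
where $w^0_j=1$, and $w_j^k/w_j^{k-1}$ equals $R^{-2}$ or $R^{-2-\ell}$ according as $j$ is wide or narrow in generation $k$. For $1\leq r\leq R^\ell$, let $w^k(r)$ be obtained from $w^k$ by multiplying the narrow entries by $r$. Thus $w^k(R^\ell)=R^{-2}w^{k-1}$.

We have $T^m=\lambda\Id$ with $\lambda=R^{-2m-\ell(m-p-1)}$. Put $h=R^{-\gamma\ell-10}$, and define $\beta=\sigma+\alpha$ by $h^m=\lambda^\beta$. Then
\begin{equation}\label{eq:alpha}
\lambda^\alpha=R^{\ell p-\sigma\ell(p+1)},\qquad 0<\alpha\leq\frac{2(p+1)}{m-p-1}<\vep.
\end{equation}

Denote the scalar coordinates by $x^1,\dots,x^n$. To each $i$ we attach two coordinates $i',i''$ of block $1$, in such a way that $i,i',i''$ are distinct and
\begin{equation}\label{eq:triples}
\{i',i''\}\subset\{l,l',l''\}\quad\hbox{only if}\quad l=i.
\end{equation}
To do this, label block $1$ by $\Z/d\Z$ and attach $\{i+1,i+3\}$ to each $i$ in this block. To the other coordinates attach distinct pairs at cyclic distance at least $4$. There are $d(d-7)/2\geq n$ such pairs.

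Let $G(x)=\ee^{-|x|^2/2}$ in any dimension. Write $x=(x',x'')$, where $x'=(x_{-p},\dots,x_0)$ collects the wide blocks of generation $0$. Define
\[
\Phi(y)=\int_1^{R^3}G(y/t)\,t^{-\nu-1}\,dt,\qquad \Omega(y)=\int_1^{R^\ell}G(y/r)\,r^{\gamma-1}\,dr,\qquad g(x)=\sum_ix^ix^{i'}x^{i''}G(x),
\]
and
\[
V(x)=\Omega(x'')\prod_{j=-p}^0\Phi(x_j)+\varkappa G(x)+\varkappa^2g(x),\qquad V_k=h^k\,V\circ T^{-k},\qquad v=\sum_{k\in\Z}\big(V_k(0)-V_k\big).
\]
Since $V$ is a Schwartz function, $\nabla V(0)=0$ and $0<\beta<2$, the series converges. We have $v\in\mathcal X^\beta$ and $v\circ T=hv$. For a Fourier multiplier $a$, put
\[
\Psi[a](z)=\sum_{k\in\Z}\big(a(D)V_k(z)-a(D)V_k(0)\big),
\]
and write $\Psi_B$ when $a=\langle B\xi,\xi\rangle^s$. This series converges because $0<\alpha<1$. For $B>0$ its sum is $\tL_Bv$. Moreover,
\begin{equation}\label{eq:equiv}
\Psi_{TBT^t}(Tz)=h\Psi_B(z),\qquad \Psi_B(\lambda z)=\lambda^\alpha\Psi_B(z).
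\end{equation}

An operator acting in block $j$ sees generation $k$ with size
\[
S_j^k=h^k\int_1^{R^\ell}w_j^k(r)^{-\sigma}r^{\gamma-1}\,dr.
\]
Set $h_1=hR^{2\sigma}=R^{\omega-\sigma\ell}$.

\begin{lem}\label{lem:sizes}
The following hold.
\begin{enumerate}[(1)]
\item $S_j^k\lesssim R^{(m+|k|)/8}$ and $S_j^{k+m}=\lambda^\alpha S_j^k$ for all $j,k$.
\item $S_j^k\lesssim R^{\omega k}$ if $j\in\{m/2,m/2+1\}$ and $|k|\leq m/3$, or if $j=1$ and $-m/3\leq k\leq0$.
\item $S_1^1\lesssim R^{-6}$ and $\sum_{k\geq2}S_1^k\lesssim h_1R^{-6}$.
\item $S_0^k=S_1^{k+1}/h_1$ and $w_1^k(r)\geq w_0^k(r)$ for all $k,r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_j(k)=\log_R(h^k(w_j^k)^{-\sigma})$, so $e_j(0)=0$. If $j$ is narrow in generation $k$, then $e_j(k)=e_j(k-1)+\omega$ and, as $\gamma<\sigma$, $S_j^k\lesssim R^{e_j(k)}$. If $j$ is wide, then $e_j(k)=e_j(k-1)+\omega-\sigma\ell$ and $S_j^k\lesssim R^{e_j(k)+\gamma\ell}\leq R^{e_j(k-1)-6}$. In both cases the exponent is at most $2\ell(p+1)(1+|k|/m)$, which gives (1). In (2), the block is narrow throughout the range.

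For (3), note that $e_1(k)=\omega k-\sigma\ell\min\{k,p+1\}$ for $0\leq k\leq m$. This decreases while the block is wide, and for $p+1\leq k\leq m$ it is at most $e_1(1)-(\sigma-1)\ell p$. This covers $1\le k\leq m+1$, and (1) covers the rest.

The identity in (4) is a change of index. Finally, $w_1^k/w_0^k$ is $m$-periodic in $k$, equal to $1$ for $0\leq k\leq p$ and to $R^\ell$ for $p<k<m$. The ratio at $r$ lies between its values for $k$ and $k-1$.
\end{proof}

\subsection{Estimates for one generation}

For $b\in\R^n$, let $\hat b$ be the symmetric $d\times d$ matrix with entries $b_i$ in the positions $(i',i'')$ and $(i'',i')$, and zero elsewhere. Let $\Pi_j(b)$ be the $n\times n$ matrix equal to $\Id+\hat b$ on block $j$ and to zero elsewhere. We call $\sum_jt_j\Pi_j(b_j)$ \emph{admissible} if $t_j\geq0$ and $|b_j|\leq R^{-1/2}$, and we call $b_j$ the \emph{tilt} of block $j$.

The operator $L_B$ is not additive in $B$, so we work with differences. For admissible $B'$ and $B''\neq0$, with weights $t_j'$ and $t_j''$, let
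\[
a[B',B''](\xi)=\langle(B'+B'')\xi,\xi\rangle^s-\langle B'\xi,\xi\rangle^s
=s\langle B''\xi,\xi\rangle\int_0^1\langle(B'+tB'')\xi,\xi\rangle^{s-1}\,dt,
\]
\[
\mu(r)=\Big(\sum_jt_j''r_j^2\Big)\Big(\sum_j(t_j'+t_j'')r_j^2\Big)^{s-1},\qquad r\in(0,\infty)^m.
\]
Uniformly in the weights, $a=a[B',B'']$ is even and satisfies
\begin{equation}\label{eq:symbol}
a(\xi)\approx\mu\big((|\xi_j|)_j\big),\qquad |\partial^\iota a(\xi)|\lesssim a(\xi)\prod_j|\xi_j|^{-|\iota_j|},
\end{equation}
where $\iota_j$ is the part of the multi-index $\iota$ in block $j$. The derivatives of $a$ in the tilts, and $\eta\partial_\eta a[B',\eta B'']$ at $\eta=1$, obey the same upper bounds. Consequently, \emph{every bound on absolute values derived below from \eqref{eq:symbol} holds for these derivatives as well}.

\begin{lem}\label{lem:one}
Let $a=a[B',B'']$ and $\mu_k=h^k\mu(1/w^k)$.
\begin{enumerate}[(1)]
\item For $|\iota|\leq3$,
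\[
|\partial^\iota a(D)V_k(z)|\lesssim(1+R^2|z|_{k-1})^{3-\nu}\,h^k\int_1^{R^\ell}\mu\big(1/w^k(r)\big)\big(\min_jw_j^k(r)\big)^{-|\iota|}r^{\gamma-1}\,dr.
\]
\item If the tilts of block $k+1$ in $B'$ and $B''$ have length at most $\bar b$, then
\[
a(D)V_k(z)-a(D)V_k(0)\leq
\begin{cases}
\mu_k\big(C\bar b|z|_k-c|z|_k^2\big)&\hbox{if}~|z|_k\leq1\\
-c\mu_k&\hbox{if}~|z|_k\geq1.
\end{cases}
\]
\end{enumerate}
\end{lem}

\begin{proof}
Observe that $\mu((t_jr_j)_j)\leq\mu(r)\prod_j\max\{t_j,1/t_j\}^2$. Let $G_w(x)=G((x_j/w_j)_j)$. Rescale each block in the Fourier integral and integrate by parts $\nu+3$ times. The singularities at $\xi_j=0$ have order at most $\nu+5<d$, so they are integrable. We obtain
\begin{equation}\label{eq:oneG}
|\partial^\iota a(D)G_w(z)|\lesssim\mu(1/w)(\min_jw_j)^{-|\iota|}\langle z/w\rangle^{-\nu-3},
\end{equation}
and the same with $g$ in place of $G$. The Gaussians in $V_k$ have widths $t_jw_j^k(r)\leq t_jR^{-2}w_j^{k-1}$, with $t_j\geq1$, and $t_j=1$ on narrow blocks. Using only the decay exponent $\nu-3$, each $t_j$ costs a factor $t_j^{\nu-1}$, which is integrable against $t_j^{-\nu-1}dt_j$. The terms $G$ and $g$ are controlled by the range $1\le r\le2$. This proves (1).

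For (2) we may rescale to $k=0$. The first term of $V$ has nonnegative Fourier transform and $a\geq0$, so its contribution is nonpositive. The second contributes
\[
-c\varkappa\int(1-\cos(\xi\cdot z))a(\xi)G(\xi)\,d\xi\leq-c\varkappa\mu_0\min\{1,|z|^2\}.
\]
The function $a(D)g$ is odd, and is $O(\mu_0)$ in $C^3$. The Fourier transform of $g$ is a multiple of $g$. If block $1$ is not tilted, then $a$ is even in each coordinate of that block, and so $\nabla a(D)g(0)=0$. In general, $|\nabla a(D)g(0)|\lesssim\bar b\mu_0$. None of these constants depends on $\varkappa$, and (2) follows for small $\varkappa$.
\end{proof}

Suppose that $a$ is normalized so that $\mu(1/w^k(r))\lesssim\sum_jw_j^k(r)^{-\sigma}$ for all $k,r$. We have $\min_jw_j^k\geq R^{2|k|}$ for $k\leq0$, and $\min_j w^k_j\geq R^{-(\ell+2)k}$ for $k\geq0$. Hence Lemmas \ref{lem:sizes}(1) and \ref{lem:one}(1) give
\begin{align}
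\sum_{k<-m/3}\|\partial^\iota a(D)V_k\|_{L^\infty}&\lesssim R^{-m/2}&&\hbox{for}~1\leq|\iota|\leq3,\label{eq:old}\\
|\partial^\iota a(D)V_k(z)|&\lesssim R^{-mk}&&\hbox{for}~|\iota|\leq3,~\hbox{if}~k\geq1~\hbox{and}~R^2|z|_{k-1}\geq\tfrac12R^{k/2}.\label{eq:tail}
\end{align}

The next lemma says that an operator acting along the ridge produces an almost concave function.

\begin{lem}\label{lem:ridge}
Let $|b|\leq R^{-1/2}$ and $\Lambda=-L_{\Pi_0(b)}$. If $|Ty|\leq1$, then
\[
D^2(\Lambda V)(y)[Y,Y]\leq-c\,\mathbf 1_{\{|y|\leq1\}}|Y|^2+CR^{\gamma\ell+4}|TY|^2\quad\hbox{for all}~Y\in\R^n.
\]
\end{lem}

\begin{proof}
The operator $\Lambda$ acts only on $y_0$, and $|y'|\leq R^2$. We claim that
\begin{equation}\label{eq:superh}
\Lambda\Phi(y_0)=\int_1^{R^3}(\Lambda G)(y_0/t)\,t^{-\nu-\sigma-1}\,dt\approx\langle y_0\rangle^{-\nu-\sigma}.
\end{equation}
By \eqref{eq:oneG}, replacing $b$ by $0$ and $R^3$ by $\infty$ produces an error $O(R^{-1/2}\langle y_0\rangle^{-\nu-\sigma})$. The integral becomes $|y_0|^{-\nu-\sigma}\int_0^{|y_0|}t^{\nu+\sigma-d}I'(t)\,dt$, where $I(t)$ is a positive multiple of $\int_{\Ball_t}(-\Delta)^sG$. As $G$ is radially decreasing,
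\[
\int_{\Ball_t}(-\Delta)^sG=c\int_{\Ball_t}\int_{\R^d\setminus\Ball_t}\frac{G(x)-G(y)}{|x-y|^{d+\sigma}}\,dy\,dx>0.
\]
Since $\nu+\sigma<d$, an integration by parts proves \eqref{eq:superh}.

Thus $\Lambda V=\varrho(y')\Omega(y'')+\varkappa\Lambda(G+\varkappa g)$, with $\varrho\approx\langle y_0\rangle^{-\sigma}\prod_{j=-p}^0\langle y_j\rangle^{-\nu}$. From \eqref{eq:oneG} we also get
\[
|\nabla\varrho|+|D^2\varrho|\lesssim\varrho,\qquad |D^2\Lambda(G+\varkappa g)|\lesssim\varrho\,\langle y''\rangle^{\gamma-2}.
\]
For the other factor,
\[
\Omega\lesssim R^{\gamma\ell},\qquad|\nabla\Omega|^2\lesssim R^{\gamma\ell}\langle y''\rangle^{\gamma-2},\qquad D^2\Omega\leq\big(-c\langle y''\rangle^{\gamma-2}+CR^{(\gamma-2)\ell}\big)\Id.
\]
The first two bounds are direct. For the last one, extend the integral for $D^2\Omega$ to $r=\infty$, at the cost of $CR^{(\gamma-2)\ell}$. With $\rho=|y''|$, the tangential and radial eigenvalues become
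\[
-\rho^{\gamma-2}\int_0^\rho t^{1-\gamma}\ee^{-t^2/2}\,dt\quad\hbox{and}\quad-\rho^{\gamma-2}\int_0^\rho t^{1-\gamma}\big(t\ee^{-t^2/2}\big)'\,dt.
\]
Both are at most $-c\langle\rho\rangle^{\gamma-2}$, the second by integration by parts and $\gamma>1$. We absorb the mixed derivatives by Young's inequality and take $\varkappa$ small. This gives
\[
D^2(\Lambda V)[Y,Y]\leq-c\varrho\langle y''\rangle^{\gamma-2}|Y''|^2+CR^{\gamma\ell}\big(|Y'|^2+R^{-2\ell}|Y''|^2\big).
\]
The last parenthesis equals $R^4|TY|^2$, and the lemma follows after increasing $C$.
\end{proof}

\subsection{The position of the maximum}

\begin{lem}\label{lem:position}
Let $t_0\geq0$, $t_1>0$ and $|b_0|\leq R^{-1/2}$. For $|b|\leq R^{-1/2}$, put
\[
f=\frac{\Psi[a]}{t_1(t_0+t_1)^{s-1}},\qquad a=a[t_0\Pi_0(b_0),t_1\Pi_1(b)].
\]
Let $|x|\leq2/R$, and assume either
\[
{\rm(A)}\quad|x|\geq1/R,\qquad\hbox{or}\qquad{\rm(B)}\quad t_0=0~\hbox{and}~|x|_1\geq1/R.
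\]
For every $|q|\leq1/R$ there is a unique $b$ with $\nabla f(x)=q$. It is continuous in all the data, and its derivatives in $q$ and $b_0$ are $O(1)$. If $q=0$, then
\begin{equation}\label{eq:max}
f(z)\leq f(x)-c\min\{1,|z-x|^2\}\quad\hbox{for}~|z|\leq R^{m/4}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:sizes}(4), $\mu(1/w^k(r))\leq t_1(t_0+t_1)^{s-1}w_1^k(r)^{-\sigma}$, with equality for $k=0$, $r=1$. So the $k$th term $f_k$ of $f$ is $O(S_1^k)$, and \eqref{eq:old}, \eqref{eq:tail} apply. Let $(k_0,h_*)=(0,1)$ in case (A) and $(k_0,h_*)=(1,h_1)$ in case (B). Split $f=f^-+f^+$, where $f^+=\sum_{k>k_0}f_k$. By Lemma \ref{lem:sizes}(3) and \eqref{eq:tail},
\begin{equation}\label{eq:fplus}
|f^+|\lesssim h_*R^{-6}~\hbox{in}~\R^n,\qquad f^+=\hbox{const}+O(R^{-m})~\hbox{in}~C^2\big(\{|z|_{k_0}\geq1/(2R)\}\big).
\end{equation}
The first two derivatives of $\sum_{k<0}f_k$ are $O(R^{-2})$, by Lemmas \ref{lem:sizes}(2), \ref{lem:one}(1) and \eqref{eq:old}. In case (B), Lemma \ref{lem:one}(1) also gives
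\[
|\nabla f_1|\lesssim h_1R^{\ell+2}\int_1^{R^\ell}r^{\gamma-2}\,dr\lesssim R^{2\sigma-8}\leq R^{-4}.
\]

\noindent\textit{-- Step 1. The choice of $b$.} At $b=b_0=0$, the derivative $\partial_{b_i}\partial_jf_0(0)$ is a fixed nonzero multiple of
\[
\sum_l\int\xi^j\,\xi^l\xi^{l'}\xi^{l''}\,\xi^{i'}\xi^{i''}\Big(\frac{t_0|\xi_0|^2+t_1|\xi_1|^2}{t_0+t_1}\Big)^{s-1}G(\xi)\,d\xi.
\]
By parity and \eqref{eq:triples}, only $j=l=i$ contributes. Hence these derivatives form a diagonal matrix $J$ with $|J|+|J^{-1}|\lesssim1$. Also $\nabla f_0(0)=0$ when $b=0$. The bounds above, which hold for derivatives in the tilts too, show that
\[
\nabla f(x)\big|_{b=0}=O(1/R),\qquad\partial_b\nabla f(x)=J+O(R^{-1/2}),\qquad\partial_{b_0}\nabla f(x)=O(1).
\]
The contraction principle gives the assertions about $b$, and $|b|\lesssim1/R$. From now on, $q=0$.

\smallskip
\noindent\textit{-- Step 2. Small $z$.} The even part of $V$ has Fourier transform at least that of $\varkappa G$, so $D^2f_0(0)\leq-c\Id$. As $|D^3f_0|\lesssim1$, the same holds, with a smaller $c$, in a ball $|z|\leq c_0\le1$ with $c_0$ independent of $R$. In case (B), $f_1(z)=h_1(\Lambda V)(T^{-1}z)+\hbox{const}$, and $h_1R^{\gamma\ell+4}\leq R^{-2}$. By Lemma \ref{lem:ridge}, in both cases
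\[
D^2f^-(z)[Y,Y]\leq-c|Y|^2-ch_*\mathbf 1_{\{|z|_{k_0}\leq1\}}|Y|_{k_0}^2\quad\hbox{for}~|z|\leq c_0.
\]
Since $\nabla f(x)=0$, the difference $f(z)-f(x)$ is the sum of the first order Taylor remainders of $f^-$ and $f^+$ at $x$. That of $f^-$ is at most $-c|z-x|^2$. For that of $f^+$ we use \eqref{eq:fplus}.

If $|z-x|_{k_0}\leq1/(2R)$, it is $O(R^{-m}|z-x|^2)$. If $|z-x|_{k_0}$ and $|z|_{k_0}$ are both at least $1/(2R)$, it is $O(R^{-m})$, while $|z-x|\geq R^{-\ell-4}$. If $|z|_{k_0}\leq1/(2R)$, it is $O(h_*R^{-6})$. In this last case, the segment from $z$ to $x$ stays in $\{|\cdot|_{k_0}\leq1\}$ for a $|\cdot|_{k_0}$-length of at least $1/(2R)$. So the remainder of $f^-$ is at most $-c|z-x|^2-ch_*R^{-2}$. This proves \eqref{eq:max} for $|z|\leq c_0$.

\smallskip
\noindent\textit{-- Step 3. Large $z$.} Let $c_0\leq|z|\leq R^{m/4}$. Lemma \ref{lem:one}(2) gives $f_0(z)\leq-c$, and $f_k(z)\leq C/R$ for $-m/3\leq k<0$. The earlier terms add up to $O(R^{-m/4})$ by \eqref{eq:old}, and those with $k\geq1$ to $O(R^{-6})$. Since $f(x)=O(1/R)$, \eqref{eq:max} follows.
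\end{proof}

\subsection{The value of the maximum}

The maximum in \eqref{eq:max} is positive, so by \eqref{eq:equiv} it is not global. We lower it to zero by adding a very weak operator in block $m/2$. This block becomes rough only in much later generations, so near $x$ the effect is almost exactly to subtract a constant. The $p$ extra wide blocks were introduced to make this possible.

\begin{prop}\label{prop:field}
There is a continuous field $B(x)>0$ on $\R^n\setminus\{0\}$, with $B(Tx)=TB(x)T^t$, such that $\Psi_{B(x)}$ has the properties in the last sentence of Theorem \ref{thm:profile}. Moreover, $B\mapsto(\Psi_B(x),\nabla\Psi_B(x))$ is a submersion at $B(x)$.
\end{prop}

\begin{proof}
By \eqref{eq:equiv}, it is enough to work in the fundamental domain $\mathcal U=\{|x|\leq2/R\leq|x|_1\}$ of $T$ and to match the two boundary components. For $x\in\mathcal U$, let $\chi_1=\min\{1,2-R|x|\}$ and $\chi_0=1-\chi_1$. Let $\mathcal W=\{R^{-m/4}\leq|z|\leq R^{m/4}\}$, and let $\mathcal O\subset\mathcal W$ be the ball of radius $R^{-\ell-4}$ about $x$. We use the norm
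\[
\|f\|=\|f\|_{L^\infty(\mathcal W)}+\|f\|_{C^2(\mathcal O)}.
\]
Notice that \eqref{eq:tail} applies in $\mathcal O$ for $k\geq2$, and in $\mathcal W$ for $k>m/3$.

\smallskip
\noindent\textit{-- Step 1. The main part.} For $|q|\leq R^{-5}$, set
\[
B^0=\chi_0\Pi_0(b_0)+\chi_1T\Pi_0(b_1)T^t=\chi_0\Pi_0(b_0)+\chi_1R^{-4}\Pi_1(b_1),
\]
so that $\Psi_{B^0}=\chi_0^s\Psi_{\Pi_0(b_0)}+\Psi[a]$ with $a=a[\chi_0\Pi_0(b_0),\chi_1R^{-4}\Pi_1(b_1)]$. Where $\chi_0>0$, we determine $b_0$ by $\nabla\Psi_{\Pi_0(b_0)}(x)=\chi_0^{1-s}q$. This is case (B) of Lemma \ref{lem:position} at the point $Tx$, because $h_1\Psi_{\Pi_0(b)}(z)=\Psi_{\Pi_1(b)}(Tz)$. Where $\chi_1>0$, we then determine $b_1$ by $\nabla\Psi[a](x)=\chi_1q$. This is case (A) if $\chi_0>0$ and case (B) otherwise, and the normalizing factor is at least $\chi_1R^{-4}$.

The matrix $B^0=B^0(x,q)$ is continuous, the tilts have $q$-derivatives $O(R^4)$, and $\nabla\Psi_{B^0}(x)=q$. Adding the two inequalities \eqref{eq:max}, we find that for $q=0$
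\begin{equation}\label{eq:main}
\Psi_{B^0}(z)\leq\Psi_{B^0}(x)-R^{-O(\ell)}\min\{1,|z-x|^2\}\quad\hbox{for}~|z|\leq R^{m/4}.
\end{equation}
Taking $z=0$ gives $\Psi_{B^0}(x)\geq R^{-O(\ell)}$. Lemma \ref{lem:sizes} gives $\sum_{k\geq-m/3}(S_0^k+S_1^k)\leq R^{O(\ell)}$. Together with \eqref{eq:old} and \eqref{eq:tail}, this yields, for all $q$,
\begin{equation}\label{eq:poly}
\|\Psi_{B^0}\|+\|\partial_q\Psi_{B^0}\|\leq R^{O(\ell)}.
\end{equation}

\smallskip
\noindent\textit{-- Step 2. The weak part.} Let
\[
\Pi_*=\Pi_{m/2}(0)+R^{-m}\Id,\qquad B_*=\chi_0\Pi_*+\chi_1T\Pi_*T^t,\qquad B=B^0+\eta B_*>0,
\]
where $0<\eta^s\leq R^{-2\ell p/5}$. With $a_*=a[B^0,\eta B_*]$, write
\[
\Psi_B=\Psi_{B^0}-\tau+E,\qquad\tau=\sum_{k>m/3}a_*(D)V_k(0),\qquad E=\Psi[a_*]+\tau.
\]
For $a_*$ we have $\mu(r)\leq\eta^s(r_{m/2}^\sigma+r_{m/2+1}^\sigma+R^{-m/2}\sum_jr_j^\sigma)$. By Lemma \ref{lem:sizes}(1),(2), generation $k$ has size $O(\eta^sR^{\omega k})$ for $|k|\leq m/3$. This is $O(R^{-\ell p/15})$ in that whole range. For $k\leq1$, derivatives of these terms are at most $\eta^sR^{O(\ell)}$. All other contributions to $\|E\|$ are covered by \eqref{eq:old} and \eqref{eq:tail}. As $p$ is large,
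\begin{equation}\label{eq:E}
\|E\|+\|\partial_qE\|+\|\eta\partial_\eta E\|\leq R^{-\ell p/16}.
\end{equation}
The number $\tau$ is the integral of $a_*$ against a nonnegative function, since the odd parts do not contribute. By \eqref{eq:symbol} and the inequality $\eta\partial_\eta a_*\geq sa_*$,
\begin{equation}\label{eq:tau}
\eta\partial_\eta\tau\geq s\tau,\qquad|\partial_q\tau|\lesssim R^4\tau.
\end{equation}
Clearly $\tau\to0$ as $\eta\to0$. At the largest $\eta$, keep only the term $\varkappa G$ of generation $k=m/2-1$, and use $a_*\geq\eta^s\langle B_*\xi,\xi\rangle^s-\langle B^0\xi,\xi\rangle^s$. Blocks $m/2$ and $m/2+1$ are narrow in generations $1,\dots,k$. Hence
\begin{equation}\label{eq:taularge}
\tau\geq\eta^sR^{\omega k-O(\ell)}-R^{O(\ell)}\geq R^{\ell p/11}.
\end{equation}

\smallskip
\noindent\textit{-- Step 3. The choice of $q$ and $\eta$.} The equation $\nabla\Psi_B(x)=0$ reads $q=-\nabla E(x)$. By \eqref{eq:E}, it has a unique solution $q(\eta)$ with $|q|\leq R^{-5}$, and $|q|+|\eta q'|\lesssim R^{-\ell p/16}$. By \eqref{eq:poly}, we still have $R^{-O(\ell)}\leq\Psi_{B^0}(x)\leq R^{O(\ell)}$. Thus $\eta\mapsto\Psi_B(x)$ is positive for small $\eta$ and, by \eqref{eq:taularge}, negative at the largest $\eta$. At any zero, $\tau\geq R^{-O(\ell)}$, and \eqref{eq:poly}--\eqref{eq:tau} give
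\[
\eta\frac{d}{d\eta}\Psi_B(x)\leq-\frac s2\tau+R^{O(\ell)-\ell p/16}<0.
\]
So there is exactly one zero, and it defines a continuous $B(x)$. The same computations show that $(q,\eta)\mapsto(\nabla\Psi_B(x),\Psi_B(x))$ has invertible differential there, which gives the submersion property. If $|x|=2/R$ and $(q,\eta)$ is the solution at $x$, then $(h(T^t)^{-1}q,\eta)$ is a solution at $Tx$ by \eqref{eq:equiv}. Uniqueness gives $B(Tx)=TB(x)T^t$.

\smallskip
\noindent\textit{-- Step 4. The sign of $\Psi_B$.} The function $\Psi_B+\tau-\Psi_{B^0(x,0)}$ has norm at most $R^{O(\ell)-\ell p/16}$, and its gradient vanishes at $x$. By \eqref{eq:main}, $D^2\Psi_B(x)<0$ and $\Psi_B<\Psi_B(x)=0$ in $\mathcal W\setminus\{x\}$.

By \eqref{eq:equiv}, it remains to show that $\Psi_B(z)<0$ for $\lambda R^{m/4}\leq|z|\leq R^{-m/4}$. The terms with $k\leq0$ add up to at most $R^{O(\ell)}|z|$. To the others we apply Lemma \ref{lem:one}(2) with $a=a[0,B]$. For $1\leq k\leq m-2$, block $k+1$ is not tilted, so the term is nonpositive. For $k\geq m-1$ we have $|z|_k\geq1$, so the term is at most $-c\mu_k$. Finally, $\mu_m\geq c\lambda^\alpha R^{-4}$. By \eqref{eq:alpha} and the choice of $m$,
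\[
\Psi_B(z)\leq R^{O(\ell)-m/4}-cR^{-2\ell(p+1)-4}<0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Now $R$ is fixed. The bound on $n=m(10m+6)$ follows by taking $m$ as small as allowed.

We first check that $\Psi_B(z)$ is analytic in $B>0$ and $z\neq0$. The function $W=V_0+\dots+V_{m-1}$ is a superposition of Gaussians and their third derivatives, with covariances in a compact set of positive matrices. We have
\[
L_BW(z)=c\int_0^\infty\big(\E\,W(z+\sqrt tB^{1/2}X)-W(z)\big)\,t^{-1-s}\,dt,
\]
and the expectation adds $tB$ to each covariance. Thus $L_BW(z)$ extends to a bounded holomorphic function for $B$ in a complex neighborhood of any positive matrix and $|\im z|<c(1+|\re z|)$. The series
\[
\Psi_B(z)=\sum_{j\in\Z}\lambda^{j\alpha}\big(L_BW(0)-L_BW(\lambda^{-j}z)\big)
\]
therefore converges locally uniformly for $|\im z|<c|\re z|$. In the same way, $v$ is analytic.

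Divide $B(x)$ by its trace, so that it is defined on $M$. The map
\[
\Xi(x,B)=\big(|x|^{-\alpha}\Psi_B(x),\,|x|^{1-\alpha}\nabla\Psi_B(x)\big),\qquad x\in M,
\]
is analytic and vanishes at $(x,B(x))$. There $\partial_B\Xi$ has a continuous right inverse $J(x)$. Approximate $B$ and $J$ uniformly by analytic maps $\bar B$ and $\bar J$. The implicit function theorem gives a small analytic solution $t(x)\in\R^{n+1}$ of $\Xi(x,\bar B+\bar Jt)=0$. Put $\bB=\bar B+\bar Jt$. Then $|z|^{-\alpha}\Psi_{\bB(x)}(z)$ vanishes at $x$ with its gradient, and is as close as we wish to $|z|^{-\alpha}\Psi_{B(x)}(z)$ in $C^2(M)$. So $x$ is still its only maximum point, and is nondegenerate.

It remains to prove that $D^2v>0$. For fixed $y$, the function $\delta(v,\cdot,y)$ tends to zero at infinity. Suppose it has a negative minimum at $x$. Let $B=\bB(x)$, or any value of $\bB$ if $x=0$. Then
\[
0<L_B\big(\delta(v,\cdot,y)\big)(x)=\Psi_B(x+y)+\Psi_B(x-y)-2\Psi_B(x)\leq0,
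\]
which is absurd. Hence $v$ is convex. If $\partial_{ee}v(x)=0$ for some $x,e\neq0$, then $\partial_{ee}\Psi_{\bB(x)}(x)=L_{\bB(x)}\partial_{ee}v(x)\geq0$, contrary to the nondegeneracy of the maximum.
\end{proof}

\section{Proof of Theorem \ref{thm:universal}}\label{sec:universal}

We perturb the function $\mathcal P(e)=\prod_{i=1}^N|e_i|^{\sigma/N}$, for which all diagonal matrices are optimal. The diagonal matrices in $\M$ are written $\ee^\zeta$, with $\zeta\in H=\{\zeta\in\R^N:\sum\zeta_i=0\}$. Let $\kappa=\E\,\mathcal P(X)$.

\begin{lem}\label{lem:product}
On positive definite matrices $C$ with unit diagonal, the function
\[
\varphi(C)=(\det C)^{-s/N}\,\E\,\mathcal P(C^{1/2}X)
\]
is proper. It attains its minimum $\kappa$ only at $C=\Id$, where its Hessian is positive definite.
\end{lem}

\begin{proof}
The expectation is positive and continuous on the compact set of semidefinite $C$ with unit diagonal, so $\varphi$ is proper. Let $a=\sigma/N$. We may replace $C^{1/2}$ by the lower triangular Cholesky factor of $C$. Integrate successively in $X_N,\dots,X_1$, using that $\E|tX_i+c|^a\geq|t|^a\E|X_i|^a$, with equality only for $c=0$. This gives $\varphi\geq\kappa$, with equality only at $\Id$. Finally, expanding the Gaussian density and using $\E(X_i^2-1)|X_i|^a=a\E|X_i|^a$, we get
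\[
\varphi(C)=\kappa+\kappa\,\frac{a+a^2}2\sum_{i<j}C_{ij}^2+O(|C-\Id|^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
\textit{-- Step 1. The set $Z$.} By compactness, there are $P_1,\dots,P_{N_1}\in\R^n$ such that $\bB(M)$ lies in the interior of the convex cone generated by the matrices $P_i\otimes P_i$. Among the representations $\bB(x)=\sum t_iP_i\otimes P_i$ with $t_i>0$, take the one that maximizes $\sum\log t_i$. It is analytic in $x$ by the implicit function theorem. Write $t_i=\ee^{2\varpi_i(x)}$.

Regard $M$ as a subset of $\R^n\times\R^2$. Each $\varpi_i$ extends to a bounded holomorphic function on a strip around $\R^{n+2}$, real on $\R^{n+2}$. Indeed, its coefficients in products of spherical harmonics decay exponentially. So its separately harmonic extension is holomorphic near the product of the two closed unit balls, and we compose it with $y\mapsto2y/(1+y\cdot y)$ in each factor.

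Let $N=N_1+n+3$, and write $\zeta=(\zeta',\zeta'',\zeta_N)\in H$ with $\zeta'\in\R^{N_1}$ and $\zeta''\in\R^{n+2}$. For a large constant $K$, put $(y,\bar y)=\zeta''/K\in\R^n\times\R^2$ and
\[
Q(\zeta)=\sum_{i\leq N_1}\big(\zeta'_i-\varpi_i(y,\bar y)\big)^2+(y\cdot y-1)^2+(\bar y\cdot\bar y-1)^2.
\]
This function is holomorphic in the tube $\{\zeta\in H+iH:|\im\zeta_i|<\pi\}$, and $\re Q\geq c|\zeta|^2-C$ there. On $H$ it is nonnegative, and it vanishes exactly at the points $\zeta(x)\in H$ given by $\zeta'=\varpi(x)$, $\zeta''=Kx$, $x\in M$. Its Hessian is nondegenerate normally to this set. Let $A_x=\ee^{\zeta(x)}$, and let $P$ have columns $P_1,\dots,P_{N_1},0,\dots,0$. Then $PA_x^2P^t=\bB(x)$.

\smallskip
\noindent\textit{-- Step 2. Diagonal matrices.} For small $\eta>0$, let
\[
\mathcal P_\eta(e)=\prod_i(e_i^2+\eta^2e\cdot e)^{s/N},\qquad F_\eta(\zeta)=\E\,\mathcal P_\eta(\ee^\zeta X).
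\]
Then $F_\eta>\kappa$ on $H$. For all $\zeta\in\R^N$, a change of variables gives
\[
F_\eta(\zeta)=(2\pi)^{-N/2}\int_{\R^N}\mathcal P_\eta(\ee^{\zeta/2}y)\exp\Big(-\frac12\sum_i(\ee^{-\zeta_i}y_i^2+\zeta_i)\Big)\,dy.
\]
This is holomorphic for $|\im\zeta_i|<\pi/2$. Adding $c$ to all the $\zeta_i$ multiplies it by $\ee^{\sigma c}$. Hence $F_\eta$ is holomorphic near the tube of all $\zeta\in H+iH$ with $|\im(\zeta_i-\zeta_j)|\leq2\pi/3$ for all $i,j$. There $|F_\eta|\leq C\ee^{C|\zeta|}$ uniformly in $\eta$, and $F_\eta\to\kappa$ pointwise as $\eta\to0$. Write
\[
\ee^{-Q(\zeta)}\big(F_\eta(\zeta)-\kappa\big)=\int_H\Upsilon(\xi)\ee^{i\xi\cdot\zeta}\,d\xi.
\]
The left side has Gaussian decay in the tube, so $\Upsilon$ is entire. For $\xi\in H$, the maximum of $\xi\cdot\im\zeta$ over the tube is $\frac\pi3\sum|\xi_i|$. Shifting the contour, we obtain
\[
|\Upsilon(\xi+i\xi')|\leq C(\xi',\eta)\exp\Big(-\frac\pi3\sum|\xi_i|\Big)\quad\hbox{for}~\xi,\xi'\in H,
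\]
with $C(\xi',\eta)$ locally bounded in $\xi'$ and $C(0,\eta)\to0$ as $\eta\to0$. On the other hand,
\[
\mathfrak m(\xi):=\E\prod_j|X_j|^{z_j}=\prod_j\frac{2^{z_j/2}}{\sqrt\pi}\Gamma\Big(\frac{1+z_j}2\Big),\qquad z_j=\frac\sigma N+i\xi_j.
\]
The function $1/\mathfrak m$ is entire. By Stirling's formula, for bounded $\xi'$ its size at $\xi+i\xi'$ is at most a polynomial times $\exp(\frac\pi4\sum|\xi_i|)$. We may therefore define
\[
\mathcal P'(e)=\mathcal P(e)\int_H\frac{\Upsilon(\xi)}{\mathfrak m(\xi)}\prod_j|e_j|^{i\xi_j}\,d\xi,\qquad\Theta_0=\mathcal P_\eta-\mathcal P'.
\]
The integral is a real function of the projection of $(\log|e_j|)_j$ onto $H$. Shifting the contour once more, we see that it decays faster than any exponential, with all its derivatives. Hence $\mathcal P'$ is smooth in $\R^N\setminus\{0\}$ and flat on the coordinate hyperplanes. Also $|\mathcal P'|\leq\eta'\mathcal P$, where $\eta'\to0$ with $\eta$. So $\Theta_0$ is smooth and positive away from the origin, $\sigma$-homogeneous, even in each variable, and $\Theta_0\geq(1-\eta')\mathcal P$. By Fubini's theorem,
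\begin{equation}\label{eq:diag}
F(\ee^\zeta)=\kappa+\big(1-\ee^{-Q(\zeta)}\big)\big(F_\eta(\zeta)-\kappa\big).
\end{equation}
Among diagonal matrices, $F$ thus attains its minimum $\kappa$ exactly on $Z$, with nondegenerate normal Hessian.

\smallskip
\noindent\textit{-- Step 3. General matrices.} Every $A\in\M$ can be written uniquely as $A^2=(\det C)^{-1/N}\ee^\zeta C\ee^\zeta$, with $C$ as in Lemma \ref{lem:product} and $\zeta\in H$. Then
\[
F(A)=\varphi_\zeta(C):=(\det C)^{-s/N}\,\E\,\Theta_0(\ee^\zeta C^{1/2}X).
\]
Suppose $F(A)\leq\kappa$. The following limits, as $\eta\to0$, are uniform over all such $A$. First, $(1-\eta')\varphi(C)\leq\kappa$, so $C\to\Id$. Second, the homogeneous function $\Theta_0(\ee^\zeta\,\cdot)-(1-\eta')\mathcal P$ is nonnegative, and its expectation at $C^{1/2}X$ is at most $\eta'\kappa$. Hence $\Theta_0(\ee^\zeta\,\cdot)\to\mathcal P$ in $L^1(\S^{N-1})$. Differentiating the Gaussian density, we conclude that $\varphi_\zeta\to\varphi$ in $C^2$ near $\Id$.

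Since $\Theta_0$ is even in each variable, $\nabla\varphi_\zeta(\Id)=0$ for every $\zeta$. By Lemma \ref{lem:product}, for small $\eta$,
\[
\kappa\geq\varphi_\zeta(C)\geq F(\ee^\zeta)+c|C-\Id|^2.
\]
By \eqref{eq:diag}, $A\in Z$. At points of $Z$ the Hessian in $C$ is positive definite, and the mixed derivatives in $(\zeta,C)$ vanish. It only remains to divide $\Theta_0$ by $\kappa$.
\end{proof}

\section{Proof of Theorems \ref{thm:MA}, \ref{thm:obstacle} and \ref{thm:Bellman}}\label{sec:final}

Fix $v$, $\bB$ and $\beta=\sigma+\alpha$ from Theorem \ref{thm:profile}, and the corresponding $P$, $\Theta_0$, $F$ and $Z$ from Theorem \ref{thm:universal}. Note that $\beta+\alpha<2$, since $\alpha<1-s$. We first invert the linearized operator.

\begin{lem}\label{lem:inverse}
For some $\beta'\in(\beta,\beta+\alpha)$ there is a bounded linear map $\mathcal S:\mathcal Y^{\beta'-\sigma}\to\mathcal X^{\beta'}$ such that $\tL_{\bB(x)}(\mathcal Sf)(x)=f(x)$ for all $x\neq0$.
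\end{lem}

\begin{proof}
Let $z\in\mathbb C$, and let $w$ be a complex function with $w(\lambda x)=\lambda^zw(x)$. For $-1<\re z<\sigma$ and $\rho>|x|$,
\begin{align*}
L_Bw(x)={}&\PV\int_{|y|<\rho}(w(y)-w(x))K_B(y-x)\,dy\\
&+\int_{|y|>\rho}\big[(w(y)-w(x))K_B(y-x)-w(y)K_B(y)\big]\,dy+\frac1{1-\lambda^{\sigma-z}}\int_{\rho<|y|<\rho/\lambda}wK_B.
\end{align*}
The right side is meaningful on the connected set $\{-1<\re z<2,\ \lambda^{z-\sigma}\neq1\}$. For $\re z>\sigma$ its last term equals $-\int_{|y|<\rho}wK_B$, and the whole expression is $\tL_Bw(x)$.

Using this formula, we obtain a holomorphic family of operators
\[
\mathcal L_z:C^{2+\vartheta+\sigma}(M)\to C^{2+\vartheta}(M),\qquad\mathcal L_zf(x)=|x|^{\sigma-z}L_{\bB(x)}\big(|\cdot|^zf\big)(x).
\]
Each is an elliptic pseudodifferential operator on the compact manifold $M$, with the real scalar principal symbol $-|x|^\sigma\langle\bB(x)\xi,\xi\rangle^s$. Such an operator is Fredholm of index zero between H\"older spaces of noninteger order, see \cite{Taylor}.

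If $z$ is purely imaginary and $\lambda^z\neq1$, then $\mathcal L_z$ is injective. Indeed, let $w=|x|^zf$ with $\mathcal L_zf=0$. The function $|w|$ attains its maximum, and after multiplying by a constant we may assume that $w\geq0$ at that point. The equation there forces $\re w$, and hence $w$, to be constant. So $w=0$. By the analytic Fredholm theorem, $\mathcal L_z$ is invertible outside a discrete set. This set is periodic in $\im z$, with period $2\pi/|\log\lambda|$. It therefore misses some strip $|\re z-\beta'|\leq\eta$ contained in $\beta<\re z<\beta+\alpha$.

Let $f$ be supported in $\{1/2\leq|x|\leq2/\lambda\}$, and put $f_z=\sum_j\lambda^{-j(z-\sigma)}f(\lambda^j\cdot)$. For $z$ in the strip, there is a unique $w_z$ with $w_z(\lambda x)=\lambda^zw_z(x)$ and $\tL_{\bB(x)}w_z(x)=f_z(x)$. It is holomorphic and periodic in $z$. By Cauchy's theorem, its mean $w$ over a period in $\im z$ does not depend on $\re z$. Hence $w\in\mathcal X^{\beta'-\eta}\cap\mathcal X^{\beta'+\eta}$, with norms controlled by that of $f$. The mean of $f_z$ is $f$, so $\tL_{\bB(x)}w(x)=f(x)$.

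For general $f\in\mathcal Y^{\beta'-\sigma}$, use a $\lambda$-invariant partition of unity, solve for each rescaled piece, and take the real part of the sum. The piece at scale $\lambda^j$ contributes at most $C\|f\|\rho^{\beta'}\min\{\rho/\lambda^j,\lambda^j/\rho\}^\eta$ at scale $\rho$, which is summable.
\end{proof}

Next we expand the nonlinear operator. Let $\mathcal K$ be a compact convex set of positive definite matrices containing $\bB(M)$ in its interior, and let $\mathcal H=C^{12}(\mathcal K)$. Let $\mathcal Z\subset\M$ be a small closed tubular neighborhood of $Z$, on which $PA^2P^t\in\mathcal K$. For $f\in\mathcal H$ and $t>0$, define
\[
\mathcal G(t,f)=\max_{A\in\mathcal Z}\Big\{f(PA^2P^t)-\frac{F(A)-1}t\Big\},\qquad\mathcal G(0,f)=\max_{x\in M}f(\bB(x)).
\]
Then $\mathcal G(t,\rho f)=\rho\,\mathcal G(t\rho,f)$ for $\rho>0$. For $x\in M$, let $f_x(B)=|x|^{-\alpha}\tL_Bv(x)$.

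\begin{lem}\label{lem:expand}
For $x\in M$ and for small $t\geq0$ and $\|f\|_{\mathcal H}$,
\[
\mathcal G(t,f_x+f)=f(\bB(x))+\mathcal N(x,t,f),
\]
where $\mathcal N$ has bounded derivatives up to order six, $\mathcal N(x,0,0)=0$ and $\partial_f\mathcal N(x,0,0)=0$.
\end{lem}

\begin{proof}
The function $(x,x')\mapsto f_x(\bB(x'))$ on $M\times M$ is nonpositive and vanishes exactly on the diagonal. Its Hessians in $x$ and in $x'$ therefore agree there. So $x'=x$ is its only maximum point in $x'$, and is nondegenerate.

By the Morse--Bott lemma, we can parametrize $\mathcal Z$ by $x'\in M$ and a normal vector $y$ so that $F-1=|y|^2$. Write $(f_x+f)(PA^2P^t)=k(x',y)$. Since $k$ is Lipschitz, a maximizer has $y=ty'$ with $y'$ bounded. The quantity to be maximized is
\[
k(x',0)+t\Big[\int_0^1\partial_yk(x',\theta ty')\cdot y'\,d\theta-|y'|^2\Big].
\]
For small $t$, the bracket has a unique nondegenerate maximum in $y'$. The resulting function of $x'$ is $C^2$ close to $f_x(\bB(x'))$, so it too has a unique nondegenerate maximum. Two applications of the implicit function theorem give the regularity of $\mathcal N$. At $t=0$, $f=0$ the maximum equals $0$ and is attained at $x'=x$, so its derivative in $f$ is $f\mapsto f(\bB(x))$.
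\end{proof}

\begin{prop}\label{prop:exact}
Let $t,\theta\in\{0,1\}$. There are $r>0$ and a compactly supported $U\in\mathcal X^\beta$ such that $\Theta U(0;\cdot)=0$ and
\begin{equation}\label{eq:exact}
\mathcal G\big(t,\,B\mapsto L_BU(y)\big)=\theta U(y)\quad\hbox{for}~|y|\leq r.
\end{equation}
In $\Ball_r$, the function $U$ is convex and comparable to $|y|^\beta$.
\end{prop}

\begin{proof}
Take $\chi\in C_c^\infty(\Ball_2)$ with $\chi=1$ in $\Ball_1$, and $\bar\chi\in C_c^\infty(3,4)$ with $\int\bar\chi(\rho)\rho^{-1-\sigma}d\rho=1$. Define
\[
\mathcal Ew(y)=\chi(y)w(y)-\bar\chi(|y|)\int_0^\infty(\chi w)\Big(\frac{\rho y}{|y|}\Big)\frac{d\rho}{\rho^{1+\sigma}}.
\]
We look for $U=\mathcal E(v+w)$ with $w$ in the unit ball of $\mathcal X^{\beta'}$. By construction $\Theta U(0;\cdot)=0$, so
\[
L_BU=\tL_BU=\tL_Bv+\tL_Bw+\mathcal T_B(v+w),\qquad\mathcal T_B:=\tL_B(\mathcal E-\Id).
\]
The function $(\mathcal E-\Id)(v+w)$ vanishes in $\Ball_1$ and grows at most like $|y|^{\beta'}$. Hence $\mathcal T_B(v+w)$ is smooth in $(y,B)\in\Ball_{1/2}\times\mathcal K$, with uniform bounds, and vanishes at $y=0$.

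Let $f(y)\in\mathcal H$ be the function $B\mapsto|y|^{-\alpha}(\tL_Bw+\mathcal T_B(v+w))(y)$. On the annulus $|y|\approx\rho$, for small $\rho$, its rescaled $C^{2+\vartheta}$ norm is $O(\rho^{\beta'-\beta})$. By Lemma \ref{lem:expand}, for small $y\neq0$ equation \eqref{eq:exact} becomes
\[
\tL_{\bB(y)}w=\mathcal R(w):=\theta(v+w)-\mathcal T_{\bB(y)}(v+w)-|y|^\alpha\mathcal N\big(y,t|y|^\alpha,f(y)\big).
\]
On the same annulus, the rescaled $C^{2+\vartheta}$ norm of $\mathcal R(w)$, and its Lipschitz constant with respect to $w$, are both
\[
O\big(\rho+\rho^{2\alpha}+\rho^{\alpha+2(\beta'-\beta)}\big)=o\big(\rho^{\beta'-\sigma}\big),
\]
because $0<\beta'-\beta<\alpha<1/2$. For small $r$, the map $w\mapsto\mathcal S\big(\chi(\cdot/r)\mathcal R(w)\big)$ is therefore a contraction of the unit ball of $\mathcal X^{\beta'}$. Its fixed point gives \eqref{eq:exact} for $y\ne0$, and at $y=0$ both sides vanish. Finally, $D^2v\geq c|y|^{\beta-2}\Id$ and $|D^2w|\leq C|y|^{\beta'-2}$. The last assertion follows after decreasing $r$.
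\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Bellman}]
Take $t=\theta=0$ and $\mathcal A=\bB(M)$, and rescale $\Ball_r$ to $\Ball_1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:MA} and \ref{thm:obstacle}]
Let $u_0$ be given by Lemma \ref{lem:background}, and $U$ by Proposition \ref{prop:exact} with $t=1$. Set
\[
u=u_0-U\circ P,\qquad\Sigma=\ker P.
\]
The function $U$ is compactly supported, convex near the origin and $C^2$ elsewhere. So $u$ is bounded, Lipschitz, semiconcave and of class $C^\beta$. Near the origin, $u_0-u$ is comparable to $|Px|^\beta$, and hence to $\dist(x,\Sigma)^\beta$.

By \eqref{eq:deltas} and $\Theta U(0;\cdot)=0$, for $x\in\Ball_1$ we have
\[
\Theta u(x;e)=\Theta_0(e)-\Theta U(Px;Pe)=\big(1+O(|x|^\alpha)\big)\Theta_0(e).
\]
Thus $L_{A^2}u(x)=(1+O(|x|^\alpha))F(A)$, uniformly in $A\in\M$. As $\Theta_0\geq c|e|^\sigma$, the function $F$ is proper, and its infimum outside $\mathcal Z$ exceeds $1$. For $x$ in a small ball $\Ball$, the infimum in \eqref{eq:MA} is therefore attained in the compact set $\mathcal Z$. By \eqref{eq:gauss} and \eqref{eq:exact},
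\[
\D u(x)=\min_{A\in\mathcal Z}\big\{F(A)-L_{PA^2P^t}U(Px)\big\}=1-\theta U(Px)\quad\hbox{in}~\Ball.
\]

For $\theta=0$, replacing $u$ by $\rho^{-\sigma}u(\rho\,\cdot)$, and $u_0$ likewise, with $\rho$ small proves Theorem \ref{thm:MA}.

For $\theta=1$, let $\phi=u_0-1$. Then $\D u=u-\phi$ in $\Ball$. After shrinking $\Ball$, we have $u>\phi$ and $D^2\phi>0$ there. Since $U\geq0$ near the origin, there is a nonnegative $\bar U\in C_c^\infty(\R^n\setminus\{0\})$ with $\bar U\geq-U$. The obstacle $\psi=u_0+\bar U\circ P$ satisfies $\psi>\phi$ and $\psi\geq u$ in $\R^N$, and $\psi-u=U\circ P$ near the origin. Shrinking $\Ball$ once more and recalling that $\beta<2s+\vep<1+s$, we obtain Theorem \ref{thm:obstacle}.
\end{proof}

\end{document}
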